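\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Parabolic boundary Harnack estimates across nodal sets]{Boundary Harnack estimates across singular nodal sets for parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{parabolic, nodal set, boundary Harnack, Schauder estimates}
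\subjclass[2020]{35K10, 35B65, 35B05}

\begin{abstract}
We prove that the quotient of two solutions to a linear parabolic equation with a common zero set satisfies a Harnack inequality and Schauder estimates of every order. The estimates hold in all dimensions and across the singular points of the zero set, provided that the denominator vanishes to finite order. This settles the parabolic counterpart of a problem of Mangoubi. The Harnack inequality holds for leading coefficients of vanishing mean oscillation, and we show that it fails for bounded measurable ones, even for elliptic equations.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the quotient $v/u$ of two solutions to a parabolic equation
\begin{equation}\label{eq:PDE}
\cL w:=\partial_t w-\dv(A\nabla w)-B\cdot\nabla w-Vw=0
\end{equation}
when $u$ changes sign and
\begin{equation}\label{eq:Z}
Z(u)\subset Z(v),\qquad\text{where } Z(u):=\{u=0\}.
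\end{equation}
Near a zero at which $\nabla u\ne0$, such quotients are described by boundary Harnack principles. In general, however, $Z(u)$ has singular points, and the nodal domains (the components of $\{u\neq0\}$) can have arbitrarily thin necks. The classical theory then gives no uniform estimate.

Mangoubi \cite{Man14} conjectured that the quotient of two harmonic functions with the same zeros nevertheless obeys the Harnack inequality and the gradient estimate of a positive harmonic function. He proved this in the plane, and Logunov and Malinnikova \cite{LoMa15,LoMa16} proved it in all dimensions. A regularity theory for variable coefficients has since been developed in \cite{LiLi22,TTV24,TTV24b,TTV25,Fio26,Vit26}.

All of these works treat elliptic equations. Parabolic nodal sets behave differently: nodal domains can disappear in finite time, as for $u=|x|^2+2nt$, and positivity travels in one time direction only. To our knowledge, even for the heat equation it was not known whether $v/u$ is continuous at a singular zero. We therefore ask:
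\[
\textit{Does $v/u$ behave like a solution to a uniformly parabolic equation across all of $Z(u)$?}
\]
We show that it does.

\subsection{Main result}

We write $z=(t,x)\in\R^{1+n}$ and $Q_r(z)=(t-r^2,t]\times B_r(x)$. Throughout, $A$ is symmetric and
\begin{equation}\label{eq:H}
\Lambda^{-1}I\le A\le\Lambda I,\qquad |B|+|V|\le\Lambda,\qquad \frac1{|Q_r|}\int_{Q_r(z)}|A-(A)_{Q_r(z)}|\le\omega(r)
\end{equation}
for all cylinders in the domain. Here $(A)_Q$ is the mean over $Q$, and $\omega$ is nondecreasing with $\omega(0+)=0$. For estimates of order $\gamma>1$ we also assume
\begin{equation}\label{eq:Hg}
\|A\|_{C^{\gamma-1}(Q_2)}+\|B\|_{C^{\gamma-2}(Q_2)}+\|V\|_{C^{\gamma-3}(Q_2)}\le\Lambda,
\end{equation}
where $C^s$ is the parabolic H\"older space and $C^s:=L^\infty$ for $s<0$. The denominator is assumed to satisfy, for some integer $N\ge1$ and some $c_0>0$,
\begin{equation}\label{eq:N}
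\cL u=0\ \text{ and }\ |u|\le1\ \text{ in }Q_2,\qquad \|u\|_{L^\infty(Q_r(z))}\ge c_0r^N\quad\text{for all }z\in Q_1,\ r\le1 .
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $\gamma\in(0,\infty)\setminus\N$. Assume \eqref{eq:H}, and also \eqref{eq:Hg} if $\gamma>1$. Let $u$ satisfy \eqref{eq:N}, and let $v$ be a bounded weak solution to $\cL v=F$ in $Q_2$ with $F\in C^{N+\gamma-2}(Q_2)$ and $Z(u)\subset Z(v)$.
\begin{itemize}
\item[(i)] The quotient $v/u$ extends continuously to $Q_1$, and
\[
\Big\|\frac vu\Big\|_{C^\gamma(Q_1)}\le C\big(\|v\|_{L^\infty(Q_2)}+\|F\|_{C^{N+\gamma-2}(Q_2)}\big).
\]
\item[(ii)] Suppose that $F\equiv0$ and that $v$ does not change sign in any nodal domain of $u$, as is the case if $Z(u)=Z(v)$. Then, with $Q^-=Q_{1/4}(-\frac18,0)$ and $Q^+=Q_{1/4}$,
\[
\sup_{Q^-}\Big|\frac vu\Big|\le\Big\|\frac vu\Big\|_{C^\gamma(Q^-)}\le C\inf_{Q^+}\Big|\frac vu\Big| .
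\]
\end{itemize}
The constant $C$ depends only on $n,\Lambda,\omega,\gamma,N,c_0$.
\end{theorem}

For $u\equiv1$, one recovers the interior Schauder estimate and Moser's Harnack inequality for \eqref{eq:PDE}. Thus dividing by $u$ costs no regularity, whatever the shape of $Z(u)$. Part (ii) with $\gamma>1$ is the parabolic form of both inequalities conjectured by Mangoubi.

Since a source term is allowed in (i), the numerator can be any smooth function. This yields a division theorem that requires no analyticity.

\begin{corollary}\label{cor:div}
Let $\cL$ have smooth coefficients in an open set $\cO\subset\R^{1+n}$, and let $u$ be a solution to \eqref{eq:PDE} that vanishes to infinite order at no point. Then every $g\in C^\infty(\cO)$ that vanishes on $Z(u)$ is of the form $g=hu$ with $h\in C^\infty(\cO)$.
\end{corollary}

\begin{remark}\label{rem:main}
\begin{itemize}
\item[(i)] Up to normalization, \eqref{eq:N} holds for some $N,c_0$ as soon as the bounded solution $u$ has finite vanishing order at each point of $\overline{Q_1}$ (see Remark \ref{rem:finite}). For the heat equation, by analyticity in $x$, this just means that $u(t,\cdot)\not\equiv0$ for all $t\in[-1,0]$. Without this assumption $v/u$ can be unbounded (see Example \ref{ex:simple}).
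\item[(ii)] For $\gamma<1$ the matrix $A$ may be discontinuous. In this generality the Harnack inequality seems to be new for elliptic equations as well. Both parts of the theorem are false if the last condition in \eqref{eq:H} is dropped (see Example \ref{ex:rough}).
\item[(iii)] The H\"older exponents of $A$ and $F$ are optimal, and the waiting time in (ii) is necessary. In contrast to the harmonic case, the constant cannot depend on the zero set alone (see Example \ref{ex:simple}).
\end{itemize}
\end{remark}

\subsection{Discussion of the literature}

Higher order boundary Harnack estimates in regular domains are due to De Silva and Savin \cite{DeSa15}, and parabolic versions were proved in \cite{BaGa16,Kuk22}. Kim and Weidner \cite{KiWe26} recently obtained such estimates at the grazing set of kinetic Fokker--Planck equations. Their argument is the model for ours.

For elliptic equations with Lipschitz coefficients, Lin and Lin \cite{LiLi22} proved the Harnack inequality and H\"older continuity of $v/u$ across the whole nodal set. Terracini, Tortone and Vita obtained Schauder estimates across its regular part \cite{TTV24}, uniform H\"older estimates \cite{TTV25}, and $C^{1,\alpha}$ estimates in the plane \cite{TTV24b}. Fioravanti \cite{Fio26} treated nodal sets with a product structure.

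The work closest to part (i) is that of Vita \cite{Vit26}. He proves Schauder estimates for quotients of elliptic solutions under \eqref{eq:Z}, uniformly among denominators with a given doubling constant. He also approximates $v$ by polynomial multiples of $u$ and argues by blow-up. The elliptic Schauder estimates contained in Theorem \ref{thm:main}(i) are therefore due to him. Our contributions are the parabolic theory, the Harnack inequality under \eqref{eq:H}, and its failure for measurable coefficients. For the size and structure of parabolic nodal sets we refer to \cite{HuJi24,HKM25}.

\subsection{Strategy of the proof}

The central idea of \cite{KiWe26}, which has its roots in \cite{DeSa15,AbRo20}, is to expand one solution in terms of the other by a blow-up argument, and then to divide with the help of a Hopf lemma. Here the expansion reads
\begin{equation}\label{eq:exp-intro}
\|v-p_zu\|_{L^\infty(Q_r(z))}\le Cr^\gamma\|u\|_{L^\infty(Q_r(z))},
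\end{equation}
with a polynomial $p_z$. There is no fixed boundary profile, since $u$ may resemble different caloric polynomials at different points and scales. For this reason we measure the error relative to $u$. The Hopf lemma is replaced by the lower bound in Lemma \ref{lem:nondeg}(iii), and the blow-up limits are classified by a division lemma for caloric polynomials (Lemma \ref{lem:algebra}). The equation for $v-pu$ has a large source term. We show that it is a polynomial up to an admissible error and, as in \cite{KiWe26}, we control the large part by the solution itself.

Part (ii) needs a different argument, because a lower bound for $|v/u|$ gives no compactness for $v$, and because a nodal domain that disappears contains no Harnack chain to later times. We blow up only the denominator, and follow the smallness of $|v/u|$ backward in time along a segment that misses the singular set of the limit. Where the segment meets the nodal set, a Carleson estimate carries the smallness up to the zero set. The continuity from part (i) carries it across, and a one-sided estimate carries it into the next nodal domain. Passing between nodal domains at regular points is an idea from the elliptic theory \cite{LoMa15,LoMa16,LiLi22}.

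\subsection{Outline}

Section \ref{sec:prelim} contains standard estimates and the division lemma. Section \ref{sec:nondeg} treats the denominator. Parts (i) and (ii) of Theorem \ref{thm:main} are proved in Sections \ref{sec:schauder} and \ref{sec:harnack}, and the counterexamples are given in Section \ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

We use the following notation.
\begin{itemize}
\item We set $|z|=\max\{|t|^{1/2},|x|\}$, $S_rz=(r^2t,rx)$, and $\cB_r(z)=\{z':|z'-z|<r\}$.
\item We abbreviate $\|w\|_E=\|w\|_{L^\infty(E)}$. The operators $\nabla$ and $\dv$ act in $x$.
\item The degree of a polynomial counts $t$ twice, and $\cP_k$ is the space of polynomials of degree at most $k$. A nonzero polynomial $p$ satisfies $\|p\|_{Q_R}\asymp R^{\deg p}$ as $R\to\infty$, and
\begin{equation}\label{eq:poly}
\|p\|_{Q_R}\le C(n,k)(R/r)^k\|p\|_{Q_r}\qquad\text{for }p\in\cP_k,\ r\le R.
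\end{equation}
\item Unless stated otherwise, constants depend only on $n,\Lambda,\omega,\gamma,N,c_0$, and $k=\lfloor\gamma\rfloor$.
\end{itemize}

\subsection{Parabolic H\"older spaces}

For a cylinder $Q$ and $s\in(0,\infty)\setminus\N$, let
\[
\|g\|_{C^s(Q)}=\|g\|_Q+\sup_{z\in Q,\ r>0}\ \inf_{p\in\cP_{\lfloor s\rfloor}}r^{-s}\|g-p\|_{Q_r(z)\cap Q}.
\]
By Campanato's characterization, this is equivalent to the usual norm. If $g\in C^s(Q_1)$, its Taylor polynomial $\bar g\in\cP_{\lfloor s\rfloor}$ at the origin satisfies
\begin{equation}\label{eq:taylor}
\|\bar g\|_{Q_1}+r^{-s}\|g-\bar g\|_{Q_r}\le C\|g\|_{C^s(Q_1)}\qquad\text{for }r\le1.
\end{equation}
For $s<0$ the same bound holds with $\bar g=0$.

\subsection{Regularity estimates}

We use the following classical facts for $r\le1$ (see \cite{ArSe67,LSU68,Lie96}). The first three need only the first two conditions in \eqref{eq:H}.

\begin{itemize}
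\item[(S1)] If $\cL w=f+\dv G$ in $Q_r$, then for some $\sigma=\sigma(n,\Lambda)>0$,
\[
r^\sigma[w]_{C^\sigma(Q_{r/2})}+r^{-n/2}\|\nabla w\|_{L^2(Q_{r/2})}\le C\big(\|w\|_{Q_r}+r^2\|f\|_{Q_r}+r\|G\|_{Q_r}\big).
\]
The solution with zero data on the parabolic boundary exists and is bounded by $C(r^2\|f\|_{Q_r}+r\|G\|_{Q_r})$.
\item[(S2)] Nonnegative subsolutions satisfy $\|w\|_{Q_{r/2}}\le C|Q_r|^{-1}\int_{Q_r}w$.
\item[(S3)] Let $w\ge0$ be a solution in a relatively open set $\cO\subset\{t\le0\}$. Let $z_1$ be joined to a strictly later point $z_2$ by a Lipschitz curve $t\mapsto(t,x(t))$ in $\cO$. Then $\sup_{\cO_1}w\le C\inf_{\cO_2}w$ for some relative neighborhoods $\cO_i$ of $z_i$. These neighborhoods and $C$ depend only on $n$, $\Lambda$, $\cO$ and the curve.
\item[(S4)] If $\cL w=0$ in $Q_r$ and $A$ is H\"older continuous, then $r\|\nabla w\|_{Q_{r/2}}\le C\|w\|_{Q_r}$. If all coefficients are smooth, the derivatives of parabolic order $\ell$ are bounded in $Q_{r/2}$ by $C_\ell r^{-\ell}\|w\|_{Q_r}$.
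\end{itemize}

Estimate (S2) also applies to $w_+\mathbf 1_{\cO}$ whenever $w$ is continuous in $Q_r$, solves \eqref{eq:PDE} in a relatively open subset $\cO$, and vanishes on its relative boundary. Indeed, $(w-\eps e^{\Lambda t})_+\mathbf 1_\cO$ is a subsolution in $Q_r$ for every $\eps>0$.

Let $\cL_j$ satisfy \eqref{eq:H} in $Q_1(z_j)$ and let $r_j\to0$. We denote by $\widetilde\cL_j$ the operator whose coefficients are $A_j$, $r_jB_j$, $r_j^2V_j$, evaluated at $z_j+S_{r_j}z$. It satisfies \eqref{eq:H} in $Q_{1/r_j}$. Along a subsequence, its leading coefficients converge in every $L^2(Q_R)$ to a constant matrix $A_\infty$. We write $\cL_\infty=\partial_t-\dv(A_\infty\nabla\,\cdot\,)$, and we call a polynomial \emph{caloric} if it is annihilated by an operator of this form.

\begin{lemma}\label{lem:compact}
Let $D\in\N$ and $K>0$. Suppose that for every $R\ge1$ and all large $j$,
\[
\|w_j\|_{Q_R}\le KR^D,\qquad \widetilde\cL_jw_j=q_j+f_j+\dv G_j\quad\text{in }Q_R,
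\]
where $q_j\in\cP_D$ and $\|f_j\|_{Q_R}+\|G_j\|_{Q_R}\to0$. The decomposition may depend on $R$. Then a subsequence of $(w_j)$ converges, uniformly on every $Q_R$, to a polynomial. The limit is caloric if $\widetilde\cL_jw_j=0$.
\end{lemma}

\begin{proof}
Fix $R$, and suppose that $\lambda_j=\|q_j\|_{Q_R}\to\infty$ along a subsequence. Then $w_j/\lambda_j\to0$ uniformly, and by (S1) the gradients tend to zero weakly in $L^2(Q_{R/2})$. By the equation, $q_j/\lambda_j\to0$ as distributions in $Q_{R/2}$. This is impossible for a sequence of norm one in $\cP_D$. Hence $(q_j)$ is bounded.

By (S1) and a diagonal argument, a subsequence of $(w_j)$ converges uniformly on every $Q_R$ to some $W$. On each $Q_R$, $\cL_\infty W$ is a polynomial in $\cP_D$, and these polynomials must coincide. Call this polynomial $q$. The finite series $W_0=\int_0^te^{(t-s)\dv(A_\infty\nabla)}q(s,\cdot)\,ds$ is a polynomial with $\cL_\infty W_0=q$. Thus $W-W_0$ is an ancient solution of polynomial growth, and it is a polynomial by the derivative estimates for $\cL_\infty$.
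\end{proof}

\subsection{Caloric polynomials}

The harmonic analogue of the next lemma goes back to Brelot and Choquet \cite{BrCh54} and Murdoch \cite{Mur64}; see also \cite{LoMa15}. We replace orthogonality on the sphere by Gaussian orthogonality on a past time slice. We use a standard fact (see \cite{BCR98}): the common real zeros of two coprime polynomials on $\R^{1+n}$ form a finite union of smooth manifolds of dimension at most $n-1$. Such a set does not disconnect a half-space.

\begin{lemma}\label{lem:algebra}
Let $U\not\equiv0$ be a caloric polynomial.
\begin{itemize}
\item[(i)] $U$ takes both signs in every neighborhood of each of its zeros.
\item[(ii)] Every polynomial $W$ that vanishes on $Z(U)\cap\{t<0\}$ is divisible by $U$.
\item[(iii)] The set $\Sigma=\{U=0,\ \nabla U=0\}$ is contained in a finite union of smooth manifolds of dimension at most $n-1$.
\end{itemize}
\end{lemma}

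\begin{proof}
Part (i) is the strong maximum principle. For the rest, we may assume $A_\infty=I$ after a linear change in $x$. We claim that every nonconstant real factor $g$ of $U$ changes sign on some time slice in $\{t<0\}$.

Write $U=gq$ and $d=\deg U$, and denote homogeneous parts of top degree by a star. Then $U^*=g^*q^*$ is caloric and homogeneous. Hence $H=U^*(-1,\cdot)$ satisfies
\[
\mathcal AH:=\Delta H-\tfrac12x\cdot\nabla H+\tfrac d2H=0 .
\]
The operator $\mathcal A$ is symmetric in $L^2(e^{-|x|^2/4}dx)$. On polynomials in $x$ of degree less than $d$ it is triangular with positive diagonal, hence bijective. So $H$ is orthogonal to all these polynomials, and in particular to $q^*(-1,\cdot)$. This means that
\[
\int_{\R^n}g^*(-1,x)\,q^*(-1,x)^2e^{-|x|^2/4}\,dx=0 .
\]
By homogeneity, neither $g^*(-1,\cdot)$ nor $q^*(-1,\cdot)$ vanishes identically. Therefore $g^*(-1,\cdot)$ changes sign. Since $R^{-\deg g}g(-R^2,Rx)\to g^*(-1,x)$ as $R\to\infty$, the claim follows.

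By the claim, $U$ has no square factor, so it is a constant times a product of pairwise coprime irreducible polynomials $g_i$. Each $Z(g_i)$ disconnects $\{t<0\}$. Hence $W$ cannot be coprime to $g_i$, which proves (ii). The claim also shows that some derivative $\partial_{x_l}g_i$ is nonzero. It has lower degree than $g_i$, so it is coprime to $g_i$. At a point of $\Sigma$, either two of the factors vanish, or some $g_i$ vanishes together with $\nabla g_i$. This proves (iii).
\end{proof}

\section{Nondegeneracy of the denominator}\label{sec:nondeg}

In this section we derive scale invariant lower bounds from \eqref{eq:N}. We write
\[
m(z,r)=\|u\|_{Q_r(z)},\qquad m(r)=m(0,r).
\]
No frequency formula is available under \eqref{eq:H}. As in \cite{HuJi24}, we rely instead on the fact that caloric polynomials have integer degree.

\begin{lemma}\label{lem:doubling}
Let $N\ge1$ be an integer and $\nu=N+\frac12$. There is $K=K(n,\Lambda,\omega,N)$ with the following property. If $\cL u=0$ and $|u|\le1$ in $Q_1$, and $m(r_1)>Kr_1^\nu$ for some $r_1\le1$, then
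\[
m(R)\le K(R/r)^\nu m(r)\qquad\text{for all }r\le r_1\text{ and }r\le R\le1.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:poly}, we can fix $\theta\in(0,1)$ such that $\|P\|_{Q_\theta}\ge3\theta^\nu\|P\|_{Q_1}$ for all $P\in\cP_N$. Let $\mu(s)=s^{-\nu}m(s)$. We claim that there is $r_*>0$ such that
\begin{equation}\label{eq:record}
s\le r_*\ \text{ and }\ \mu(s)=\max_{[s,1]}\mu>0\qquad\Longrightarrow\qquad\mu(\theta s)\ge2\mu(s).
\end{equation}
Otherwise there are counterexamples with $s_j\to0$. The functions $\tilde u_j=u_j(S_{s_j}\cdot)/m_j(s_j)$ satisfy $\|\tilde u_j\|_{Q_R}\le R^\nu$ for $1\le R\le1/s_j$. By Lemma \ref{lem:compact}, a subsequence converges to some $P\in\cP_N$ with $\|P\|_{Q_1}=1$ and $\|P\|_{Q_\theta}\le2\theta^\nu$. This contradicts the choice of $\theta$.

Set $K=\max\{r_*^{-\nu},\theta^{-\nu}\}$. Given $r\le r_1$, let $s$ maximize $\mu$ over $[r,1]$. Then $s^{-\nu}\ge\mu(s)\ge\mu(r_1)>K$, so $s<r_*$. By \eqref{eq:record} and maximality, $\theta s<r$. Hence $m(r)\ge m(\theta s)\ge(\theta s)^\nu\mu(s)\ge(\theta r)^\nu\mu(R)$.
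\end{proof}

\begin{remark}\label{rem:finite}
Let $\cL u=0$ and $|u|\le1$ in $Q_2$. Suppose that $u$ has finite order at $z_0\in\overline{Q_1}$, that is, $\limsup_{r\to0}r^{-N}m(z_0,r)>0$ for some $N$. Then $m(z,r_1)>Kr_1^\nu$ holds for some $r_1$ at $z=z_0$, and by continuity for all nearby $z\in\overline{Q_1}$. For these $z$, Lemma \ref{lem:doubling} with $R=r_1$ gives $m(z,r)\ge r^{N+1}$ for $r\le r_1$. By compactness, finite order at every point of $\overline{Q_1}$ implies \eqref{eq:N} for some $N$ and $c_0$.
\end{remark}

\begin{lemma}\label{lem:nondeg}
Assume \eqref{eq:H} and \eqref{eq:N}, and let $z\in Q_1$.
\begin{itemize}
\item[(i)] We have $m(z,R)\le C(R/r)^{N+1/2}m(z,r)$ for $r\le R\le1$.
\item[(ii)] Let $(\cL_j,u_j)$ satisfy the same assumptions, and let $z_j\in Q_1$ and $r_j\to0$. Then a subsequence of $\tilde u_j=u_j(z_j+S_{r_j}\cdot)/m_j(z_j,r_j)$ converges, uniformly on every $Q_R$, to a caloric polynomial $U\not\equiv0$.
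\item[(iii)] There is $r_0\in(0,\frac12]$ such that for $r\le r_0$, $p\in\cP_k$ and $Q_{r/2}(z')\subset Q_r(z)$,
\[
\|p\|_{Q_r(z)}\,m(z,r)\le C\|pu\|_{Q_{r/2}(z')}.
\]
\item[(iv)] For every $\eta>0$ there is $\delta\in(0,1)$ such that $|\{|u|<\delta m(z,r)\}\cap Q_r(z)|\le\eta|Q_r|$ for $r\le\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:N}, Lemma \ref{lem:doubling} applies with $r_1=(c_0/2K)^2$. For $r\ge r_1$ we have $m(z,R)\le1\le Cm(z,r)$. This proves (i), and (ii) follows from Lemma \ref{lem:compact}.

If (iii) fails, we find a sequence as in (ii), cylinders $Q_{1/2}(z_j')\subset Q_1$, and $p_j\in\cP_k$ with $\|p_j\|_{Q_1}=1$ and $\|p_j\tilde u_j\|_{Q_{1/2}(z_j')}\to0$. In the limit, a product of two nonzero polynomials vanishes on an open set, which is impossible. If (iv) fails, we find in the same way a nonzero polynomial whose zero set has positive measure.
\end{proof}

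\section{Higher order boundary Harnack estimates}\label{sec:schauder}

In this section we prove Theorem \ref{thm:main}(i). We normalize $\|v\|_{Q_2}+\|F\|_{C^{N+\gamma-2}(Q_2)}\le1$. In the first two subsections we fix a point of $Q_1$, translate it to the origin, and work in the unit cylinder around it. Bars denote Taylor polynomials as in \eqref{eq:taylor}.

\subsection{Auxiliary results}

We first approximate $u$ by polynomials, with an error relative to the size of $u$.

\begin{lemma}\label{lem:approx}
Let $\gamma>1$. For every $r\le1$ there is $P\in\cP_{N+k}$ with $\|u-P\|_{Q_r}\le Cr^{\gamma-1}m(r)$.
\end{lemma}

\begin{proof}
Let $\bar\cL$ be the operator with the polynomial coefficients $\bar A,\bar B,\bar V$. It is uniformly parabolic in $Q_{\rho_*}$ for some constant $\rho_*\le\frac12$. By \eqref{eq:taylor}, (S4) and Lemma \ref{lem:nondeg}(i), for $\rho\le\frac12$ we have
\begin{equation}\label{eq:coeff}
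|A-\bar A|+\rho|B-\bar B|+\rho^2|V-\bar V|\le C\rho^{\gamma-1},\qquad\rho|\nabla u|\le Cm(\rho)\qquad\text{in }Q_\rho.
\end{equation}
If $r>\rho_*/4$, take $P=0$. Otherwise let $\rho_i=2^ir$ for $1\le i\le I$, where $\rho_I\in(\rho_*/2,\rho_*]$. Let $e_i$ solve
\[
\bar\cL e_i=\bar\cL u=\dv((A-\bar A)\nabla u)+(B-\bar B)\cdot\nabla u+(V-\bar V)u\quad\text{in }Q_{\rho_i}
\]
with zero data on the parabolic boundary. By (S1) and \eqref{eq:coeff}, $\|e_i\|_{Q_{\rho_i}}\le C\rho_i^{\gamma-1}m(\rho_i)$.

Put $w_i=e_{i+1}-e_i$ for $i<I$, and $w_I=u-e_I$. Then $u=e_1+\sum_iw_i$ in $Q_r$. Moreover, $\bar\cL w_i=0$ in $Q_{\rho_i}$ and
\[
\|w_i\|_{Q_{\rho_i}}\le C\rho_i^{\gamma-1}m(\rho_i)\le C2^{i(\gamma+N-1/2)}r^{\gamma-1}m(r).
\]
By (S4), the Taylor polynomial $P_i\in\cP_{N+k}$ of $w_i$ satisfies $\|w_i-P_i\|_{Q_r}\le C2^{-i(N+k+1)}\|w_i\|_{Q_{\rho_i}}$. Since $k+1>\gamma$, these errors are summable, and we take $P=\sum_iP_i$.
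\end{proof}

\begin{lemma}\label{lem:source}
There is an integer $D\ge N+\gamma+1$ with the following property. For all $p\in\cP_k$ and $\rho\le\frac12$ we can write $\cL(v-pu)=q+f+\dv G$ in $Q_\rho$, where $q\in\cP_D$ and
\[
\rho^2\|f\|_{Q_\rho}+\rho\|G\|_{Q_\rho}\le C(1+\|p\|_{Q_1})\rho^\gamma m(\rho).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:taylor} and \eqref{eq:N}, we have $\rho^2\|F-\bar F\|_{Q_\rho}\le C\rho^{N+\gamma}\le C\rho^\gamma m(\rho)$. If $\gamma<1$, then $p$ is constant, and we take $q=\bar F$, $f=F-\bar F$, $G=0$. If $\gamma>1$, we compute
\[
\cL(v-pu)=F-u\,\partial_tp+uB\cdot\nabla p+A\nabla p\cdot\nabla u+\dv(uA\nabla p).
\]
Consider the polynomials $X=\bar A\nabla p$ and $Y=\bar B\cdot\nabla p-\partial_tp-\dv X$, and let $P$ be given by Lemma \ref{lem:approx} at radius $\rho$. Since $X\cdot\nabla u=\dv(uX)-u\dv X$, the decomposition holds with
\begin{align*}
q&=\bar F+PY+2\dv(PX),\\
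f&=F-\bar F+(u-P)Y+u(B-\bar B)\cdot\nabla p+(A-\bar A)\nabla p\cdot\nabla u,\\
G&=2(u-P)X+u(A-\bar A)\nabla p.
\end{align*}
The bounds follow from Lemma \ref{lem:approx} and \eqref{eq:coeff}.
\end{proof}

\subsection{Expansions at the nodal set}

We can now prove \eqref{eq:exp-intro}. The base point need not be a zero of $u$.

\begin{proposition}\label{prop:exp}
There is $p\in\cP_k$ with $\|p\|_{Q_1}\le C$ and $\|v-pu\|_{Q_r}\le Cr^\gamma m(r)$ for all $r\le r_0$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Best approximations.}
By Lemma \ref{lem:nondeg}(i), it suffices to consider radii $r,\rho$ of the form $2^{-i}r_0$. Let $p_r\in\cP_k$ minimize $\|v-pu\|_{Q_r}$, and set $E(r)=\|v-p_ru\|_{Q_r}/m(r)$. Comparing with $p=0$, and using \eqref{eq:N} and Lemma \ref{lem:nondeg}(i),(iii), we get
\begin{equation}\label{eq:crude}
E(r)+\|p_r\|_{Q_r}\le Cr^{-N},\qquad\|p_{r/2}-p_r\|_{Q_{r/2}}\le C\big(E(r/2)+E(r)\big).
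\end{equation}
Suppose that $E(\rho)\le\Theta\rho^\gamma$ for all $\rho\ge r$. We sum the second bound over the scales between $r$ and $\rho$, using \eqref{eq:poly} and $\gamma>k$. For $\rho\ge r$ this gives $\|p_r-p_\rho\|_{Q_\rho}\le C\Theta\rho^\gamma$, and hence
\begin{equation}\label{eq:sum}
\|v-p_ru\|_{Q_\rho}\le C\Theta\rho^\gamma m(\rho),\qquad\|p_r-p_\rho\|_{Q_1}\le C\Theta\rho^{\gamma-k}.
\end{equation}
It therefore suffices to prove $E(r)\le Cr^\gamma$ for all $r$. Indeed, $p_r$ then converges as $r\to0$, and by \eqref{eq:crude} and \eqref{eq:sum} the limit has the required properties.

\textbf{Step 2. The blow-up sequence.}
Suppose that no such bound holds. Then there are admissible $(\cL_j,u_j,v_j,F_j)$ with $\sup_rr^{-\gamma}E_j(r)>j$. Let $r_j$ be the largest radius with $\Theta_j:=r_j^{-\gamma}E_j(r_j)>j$, and let $p_j$ be the minimizer at that radius. By \eqref{eq:crude}, $r_j\to0$. By the choice of $r_j$, \eqref{eq:sum} holds with $r=r_j$ and $\Theta=\Theta_j$. In particular, $\|p_j\|_{Q_1}\le C\rho^{-N-k}+C\Theta_j\rho^{\gamma-k}$ for every $\rho\ge r_j$. Letting first $j\to\infty$ and then $\rho\to0$, we obtain
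\begin{equation}\label{eq:small}
(1+\|p_j\|_{Q_1})/\Theta_j\to0.
\end{equation}
Define
\[
\tilde u_j=\frac{u_j(S_{r_j}\cdot)}{m_j(r_j)},\qquad w_j=\frac{(v_j-p_ju_j)(S_{r_j}\cdot)}{\Theta_jr_j^\gamma m_j(r_j)} .
\]
By minimality and \eqref{eq:sum}, for $R=2^i\le r_0/r_j$ we have
\begin{equation}\label{eq:wj}
\min_{p\in\cP_k}\|w_j-p\tilde u_j\|_{Q_1}=1,\qquad\|w_j\|_{Q_R}\le CR^\gamma\|\tilde u_j\|_{Q_R}\le CR^D.
\end{equation}
Lemma \ref{lem:source} with $\rho=Rr_j$ shows that $\widetilde\cL_jw_j=q_j+f_j+\dv G_j$ in $Q_R$, where $q_j\in\cP_D$ and
\[
\|f_j\|_{Q_R}+\|G_j\|_{Q_R}\le C(R)(1+\|p_j\|_{Q_1})/\Theta_j .
\]
By \eqref{eq:small}, the right-hand side tends to zero.

\textbf{Step 3. The limit.}
By Lemmas \ref{lem:compact} and \ref{lem:nondeg}(ii), along a subsequence $w_j\to W$ and $\tilde u_j\to U$, where $W$ is a polynomial and $U\not\equiv0$ is a caloric polynomial. By Lemma \ref{lem:algebra}(i), every zero of $U$ in $\{t<0\}$ is a limit of zeros of $\tilde u_j$. At these points $w_j$ vanishes, by \eqref{eq:Z}. Hence $W=0$ on $Z(U)\cap\{t<0\}$, and Lemma \ref{lem:algebra}(ii) gives $W=pU$ for a polynomial $p$. By \eqref{eq:wj}, $\|W\|_{Q_R}\le CR^\gamma\|U\|_{Q_R}$ for all $R=2^i$, so $p\in\cP_k$. But then $\|w_j-p\tilde u_j\|_{Q_1}\to0$, which contradicts \eqref{eq:wj}.
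\end{proof}

\subsection{Proof of the Schauder estimate}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
For $z\in Q_1$, let $p_z$ be the polynomial of Proposition \ref{prop:exp} at $z$, and set $h(z)=p_z(z)$. Then $|h|\le C$, and letting $r\to0$ shows that $v=hu$ in $Q_1$.

Let $r\le r_0/2$ and $z'\in Q_r(z)\cap Q_1$. Since $Q_r(z')\subset Q_{2r}(z)$, Lemma \ref{lem:nondeg}(iii) and the expansions at $z$ and $z'$ give
\[
\|p_z-p_{z'}\|_{Q_{2r}(z)}\,m(z,2r)\le C\|(p_z-p_{z'})u\|_{Q_r(z')}\le Cr^\gamma m(z,2r).
\]
Evaluating at $z'$, we find $|h(z')-p_z(z')|\le Cr^\gamma$. Larger radii are covered by $|h|\le C$. Hence $h$ is continuous and $\|h\|_{C^\gamma(Q_1)}\le C$. The extension is unique, since $\{u\ne0\}$ is dense in $Q_1$ by \eqref{eq:N}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:div}]
Every point of $\cO$ is interior to a cylinder $Q_r(z)$ with $\overline{Q_{2r}(z)}\subset\cO$. After rescaling and normalizing, \eqref{eq:N} holds by Remark \ref{rem:finite}. We apply Theorem \ref{thm:main}(i) with $v=g$ and $F=\cL g$, for every $\gamma$.
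\end{proof}

We will also need a scale invariant version. If $F\equiv0$ and $Q_{2r}(z)\subset Q_1$, then
\begin{equation}\label{eq:scaled}
\|h(z+S_r\cdot)\|_{C^\gamma(Q_1)}\le C\|h\|_{Q_{2r}(z)}.
\end{equation}
To see this, let $z'\in Q_r(z)$. Then $m(z',r)\ge c\,m(z,2r)$, by Lemma \ref{lem:nondeg}(iii) if $2r\le r_0$ and by \eqref{eq:N} otherwise. By Lemma \ref{lem:nondeg}(i), the function $u(z+S_r\cdot)/m(z,2r)$ therefore satisfies \eqref{eq:N} with exponent $N+1$ and a uniform constant. Now \eqref{eq:scaled} follows from Theorem \ref{thm:main}(i).

\section{Propagation of positivity across the nodal set}\label{sec:harnack}

In this section we prove Theorem \ref{thm:main}(ii). Let $h=v/u$, which is continuous in $Q_1$, and put $\hat v=|h|u$. In each nodal domain of $u$ we have either $\hat v=v$ or $\hat v=-v$. Thus $\hat v$ is continuous, vanishes on $Z(u)$, and solves \eqref{eq:PDE} in $\{u\ne0\}$. Replacing $u$ by $-u$ does not change $|h|$, so each statement about $\{u>0\}$ has a counterpart in $\{u<0\}$.

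\subsection{One-sided estimates}

The first lemma adapts an iteration of De Silva and Savin \cite{DeSa20}, with the level sets of $u$ in place of the distance to the boundary.

\begin{lemma}\label{lem:oneside}
There is $\delta\in(0,1)$ with the following property. If $Q_r(z)\subset Q_1$, $r\le\delta$ and $u(z)>0$, then $\mathcal G=\{u\ge\delta m(z,r)\}\cap Q_r(z)$ is nonempty and
\[
\frac12\inf_{\mathcal G}|h|\le|h(z)|\le\frac{2\|\hat v_+\|_{Q_r(z)}}{\delta\,m(z,r)} .
\]
\end{lemma}

\begin{proof}
We translate $z$ to the origin. Let $w=\pm\hat v$, $a\in\R$ and $b\ge0$, and suppose that
\begin{equation}\label{eq:ab}
w\le au\ \text{ in }\{u\ge\delta m(r)\}\cap Q_r,\qquad w\le au+b\delta m(r)\ \text{ in }\{u>0\}\cap Q_r.
\end{equation}
In $Q_r$, the function $\psi=(w-au)_+\mathbf 1_{\{u>0\}}$ is at most $b\delta m(r)$ and vanishes outside $\{0<u<\delta m(r)\}$. By (S2) and Lemma \ref{lem:nondeg}(i),(iv),
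\[
\|\psi\|_{Q_{r/2}}\le C\eta\,b\delta m(r/2)\le\tfrac b3\delta m(r/2),
\]
once we fix $\eta$ small and take the corresponding $\delta$. Hence \eqref{eq:ab} holds with $(r,a,b)$ replaced by $(\frac r2,a+\frac b3,\frac b3)$. We iterate. Since $u(0)>0$, we have $u(0)\ge\delta m(2^{-i}r)$ for large $i$, and therefore $w(0)\le(a+\frac b2)u(0)$.

For the upper bound, take $w=\hat v$ and $a=b=\|\hat v_+\|_{Q_r}/(\delta m(r))$. For the lower bound, let $\ell\ge0$ be any number with $|h|\ge\ell$ on $\mathcal G$, and take $w=-\hat v$, $a=-\ell$, $b=\ell$. This gives $|h(0)|\ge\ell/2$. In particular $\ell$ cannot be arbitrarily large, so $\mathcal G\ne\emptyset$.
\end{proof}

We call a continuous function $u$ on $\cB_{2\rho}(\zeta)$ \emph{$\eps$-flat in $\cB_\rho(\zeta)$} if, for every zero $z_0\in\cB_\rho(\zeta)$ of $u$ and every $r\le\rho$, there is a unit vector $e$ such that
\begin{equation}\label{eq:flat}
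\pm u>0\quad\text{in }\{z\in\cB_r(z_0):\pm(x-x_0)\cdot e>\eps r\}.
\end{equation}
The next lemma is a Carleson estimate of classical type (compare \cite{Sal81,HLN04}). We prove it in the form that we need.

\begin{lemma}\label{lem:carleson}
There are $\eps,C>0$, depending only on $n,\Lambda$, with the following property. Let $u$ be $\eps$-flat in $\cB_\rho(\zeta)$, where $\rho=100s\le1$, and let $d(z)$ be the parabolic distance from $z$ to $\{u\le0\}$. Let $w\ge0$ be continuous in $\cB_{2\rho}(\zeta)$, with $\cL w=0$ in $\{u>0\}$ and $w=0$ in $\{u\le0\}$. Then
\[
\|w\|_{\cB_s(\zeta)}\le CM,\qquad\text{where }M=\|w\|_{\cB_{10s}(\zeta)\cap\{d\ge s\}}
\]
is understood as a pointwise supremum.
\end{lemma}

\begin{proof}
Let $\eps\le10^{-2}$, and let $z\in\cB_{10s}(\zeta)$ satisfy $0<d=d(z)<s$. Take a nearest zero $z_0$, and let $e$ be given by \eqref{eq:flat} with $r=10d$. Since $u>0$ in $\cB_d(z)$, we have $(x-x_0)\cdot e\ge0.9d$. Hence $z^+=z+(d^2,2de)$ satisfies $d(z^+)\ge2d$, and $u>0$ within distance $d/2$ of the segment from $z$ to $z^+$. By (S3) and scaling, $w(z)\le2^\kappa w(z^+)$ for some $\kappa=\kappa(n,\Lambda)>0$.

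Starting in $\cB_{2s}(\zeta)$, we repeat this step until $d\ge s$. The total displacement is at most $4s$, and so
\begin{equation}\label{eq:chain}
w(z)\le M\max\{1,(2s/d(z))^\kappa\}\qquad\text{in }\cB_{2s}(\zeta)\cap\{u>0\}.
\end{equation}

Let $z_1$ maximize $(2s-|z-\zeta|)^\kappa w(z)$ over $\overline{\cB_{2s}(\zeta)}$. We may assume that the maximum is positive. Set $2R=2s-|z_1-\zeta|$, so that $w\le2^\kappa w(z_1)$ in $Q_R(z_1)$. Each point of $T=Q_R(z_1)\cap\{0<d<\eps R\}$ is within distance $\eps R$ of a zero in $\cB_{2R}(z_1)$. By \eqref{eq:flat} with $r=4R$, all these zeros lie in one slab of width $8\eps R$. Thus $|T|\le C\eps|Q_R|$, and (S2) and \eqref{eq:chain} give
\[
w(z_1)\le C\eps2^\kappa w(z_1)+C\big(2s/(\eps R)\big)^\kappa M .
\]
We fix $\eps$ so small that the first term can be absorbed. Then $s^\kappa\|w\|_{\cB_s(\zeta)}\le(2R)^\kappa w(z_1)\le Cs^\kappa M$.
\end{proof}

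\subsection{Crossing the nodal set}

The following proposition is the main step. It assumes no upper bound on $h$.

\begin{proposition}\label{prop:spread}
There are $r_2\in(0,10^{-3}]$ and $\lambda\in(0,\frac12]$ such that
\[
|h(z)|\ge\lambda\inf_{Q_r(z')}|h|
\]
whenever $z\in Q_{3/4}$, $r\le r_2$, $Q_r(z')\subset Q_{3r}(z)$ and $t'\le t-r^2$.
\end{proposition}

\begin{proof}
Suppose not. Then there are counterexamples with $r_j\to0$ and $\lambda_j\to0$. We rescale around $z_j$ as in Lemma \ref{lem:nondeg}(ii), so that $\tilde u_j\to U$. Let $\tilde h_j$ be the rescaling of $|h_j|$, divided by its infimum over the earlier cylinder, and let $\tilde v_j=\tilde h_j\tilde u_j$. After passing to a subsequence,
\begin{equation}\label{eq:contra}
\tilde h_j(0)\to0,\qquad\tilde h_j\ge1\ \text{ in }Q_1(z_j^*),\qquad z_j^*\to z^*=(t^*,x^*),\quad t^*\le-1.
\end{equation}
Call a point $z\in\{t\le0\}$ \emph{null} if $U(z)\ne0$ and if, along some subsequence, $\tilde h_j(y_j)\to0$ for some points $y_j\to z$. We will find a null point in the interior of $Q_1(z^*)$, which contradicts \eqref{eq:contra}.

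\textbf{Step 1. Two ways to produce null points.}
\begin{itemize}
\item[(a)] Let $z$ be null, and let an earlier point $z'$ be joined to $z$ by a Lipschitz curve $t\mapsto(t,x(t))$ in $\{U\ne0\}$. Then $\tilde v_j\to0$ uniformly near $z'$, along the same subsequence. In particular, $z'$ is null.
\item[(b)] Suppose that $y_j\to y$, $\tilde u_j(y_j)>0$ and $\tilde h_j(y_j)\to0$ along a subsequence. Then every $\overline{Q_\rho(y)}$ contains a null point at which $U>0$. The same holds with both signs reversed.
\end{itemize}
For large $j$, the function $|\tilde v_j|$ is a nonnegative solution in a fixed neighborhood of the curve in (a). So (a) follows from (S3). For (b), Lemma \ref{lem:oneside} gives points $y_j'\in Q_\rho(y_j)$ with $\tilde h_j(y_j')\to0$ and
\[
\tilde u_j(y_j')\ge\delta\|\tilde u_j\|_{Q_\rho(y_j)}\to\delta\|U\|_{Q_\rho(y)}>0 .
\]
Any limit point of $(y_j')$ is as required.

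\textbf{Step 2. Flatness at regular zeros.}
Let $\zeta=(\tau,\xi)$ satisfy $\tau<0$, $U(\zeta)=0$ and $\nabla U(\zeta)\ne0$. Let $\eps$ be as in Lemma \ref{lem:carleson}. We claim that, for some $\rho>0$ and all large $j$, $\tilde u_j$ is $\eps$-flat in $\cB_\rho(\zeta)$.

Let $K$ be the constant of Lemma \ref{lem:doubling} for $N=1$, and let $L=1+\|U\|_{\cB_2(\zeta)}$. Since $\nabla U(\zeta)\ne0$, there is $r_1\le1$ such that $\|\tilde u_j\|_{Q_{r_1}(z)}>KLr_1^{3/2}$ for all $z$ near $\zeta$ and all large $j$. For these $z$ and $j$, Lemma \ref{lem:doubling} applied to $\tilde u_j(z+\cdot)/L$ gives
\begin{equation}\label{eq:32}
\|\tilde u_j\|_{Q_R(z)}\le K(R/r)^{3/2}\|\tilde u_j\|_{Q_r(z)}\qquad\text{for }r\le r_1,\ r\le R\le1.
\end{equation}
If the claim is false, then along a subsequence \eqref{eq:flat} fails at zeros $\zeta_j\to\zeta$ of $\tilde u_j$, with radii $s_j\to0$. Consider the functions $\tilde u_j(\zeta_j+(s_j^2,0)+S_{s_j}\cdot)$, normalized in $L^\infty(Q_1)$. By \eqref{eq:32} and Lemma \ref{lem:compact}, a subsequence converges uniformly in $Q_2$ to a nonzero polynomial of degree at most one that vanishes at $(-1,0)$. This polynomial is $c\,x\cdot e$ with $c>0$ and $|e|=1$. Hence \eqref{eq:flat} holds for large $j$, a contradiction.

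\textbf{Step 3. Crossing a regular zero.}
Let $\zeta$ be as in Step 2. Using $U$ as one of the space coordinates, we find a neighborhood $\cO\subset\{t<0\}$ of $\zeta$ that is mapped onto a box by a diffeomorphism preserving $t$. The sets $\cO^\pm=\cO\cap\{\pm U>0\}$ become half-boxes. So (a) applies to any two points of $\cO^+$ with different times, and likewise in $\cO^-$. We claim:
\[
\textit{if $\cO\cap\{t>\tau\}$ contains a null point, then all points of $\cO^\pm\cap\{t<\tau\}$ are null.}
\]
By symmetry, we may assume that the null point lies in $\cO^+$, at a time $\tau'>\tau$. We pass to its subsequence. By (a), $\tilde v_j\to0$ locally uniformly in $\cO^+\cap\{t<\tau'\}$. This proves the claim for $\cO^+$.

Decrease $\rho=100s$ so that $\overline{\cB_{2\rho}(\zeta)}\subset\cO\cap\{t<\tau'\}$, and apply Lemma \ref{lem:carleson} to $\tilde u_j$ and $w=(\tilde v_j)_+$. The corresponding numbers $M_j$ tend to zero. Indeed, suppose that $y_j\in\cB_{10s}(\zeta)$, $y_j\to y$ and $\tilde u_j>0$ in $\cB_s(y_j)$. Then $U\ge0$ near $y$, so $y\in\cO^+$ by Lemma \ref{lem:algebra}(i), and hence $\tilde v_j(y_j)\to0$. We conclude that $(\tilde v_j)_+\to0$ uniformly in $\cB_s(\zeta)$.

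The norms $\|\tilde u_j\|_{Q_{s/2}(z)}$ are bounded below, uniformly for $z\in\cB_{s/2}(\zeta)$ and large $j$. So the upper bound in Lemma \ref{lem:oneside} gives
\[
\sup\big\{\tilde h_j(z):z\in\cB_{s/2}(\zeta),\ \tilde u_j(z)>0\big\}\to0 .
\]
Since $U$ changes sign near $\zeta$, there are zeros $\zeta_j\to\zeta$ of $\tilde u_j$. By flatness, $\zeta_j$ lies in the closures of both $\{\tilde u_j>0\}$ and $\{\tilde u_j<0\}$. Each $\tilde h_j$ is continuous by Theorem \ref{thm:main}(i). Therefore $\tilde h_j(\zeta_j)\to0$, and there are points $y_j\to\zeta$ with $\tilde u_j(y_j)<0$ and $\tilde h_j(y_j)\to0$. By (b), $\cO^-$ contains null points arbitrarily close to $\zeta$. Now (a) proves the claim for $\cO^-$.

\textbf{Step 4. Conclusion.}
The sets $\{\tilde u_j\ne0\}$ are dense and $\tilde h_j(0)\to0$. By continuity and (b), there is thus a null point $z_a\in\overline{Q_{1/2}}$. By Lemma \ref{lem:algebra}(iii), the lines joining $z_a$ to points of $\Sigma$ cover a set of measure zero in $\R^{1+n}$. So we can choose $z_b$ in the interior of $Q_1(z^*)$ such that $U(z_b)\ne0$ and the segment from $z_a$ to $z_b$ misses $\Sigma$.

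Time decreases strictly along this segment. The restriction of $U$ to it is a nonzero polynomial in one variable, so it has finitely many zeros, and $\nabla U\ne0$ at each of them. We use (a) between these zeros and Step 3 at each of them. It follows that $z_b$ is null, which contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Proof of the Harnack inequality}

We conclude with the point selection argument of Krylov and Safonov \cite{KrSa80}.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $z_-=(-\frac18,0)$ and $\mathcal K=\overline{Q_{1/2}(z_-)}$, and define $\beta$ by $2^{-\beta}=\lambda$. We first show that
\begin{equation}\label{eq:weak}
\inf_{Q^+}|h|\ge c\,r^\beta\inf_{Q_r(z')}|h|\qquad\text{for }z'\in\mathcal K,\ r\le r_2.
\end{equation}
By Proposition \ref{prop:spread}, a bound $|h|\ge\ell$ in $Q_r(z')$ implies $|h|\ge\lambda\ell$ in $Q_{2r}(z'+(5r^2,0))\cap Q_{3/4}$. After at most $\log_2(r_2/r)$ such steps, we have $|h|\ge r^\beta\ell$ in a cylinder $Q_{\bar r}(\bar z)$ with $\bar r\in(r_2/2,r_2]$, $\bar x=x'$ and $0\le\bar t-t'\le2\bar r^2$.

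Any $z\in Q^+$ satisfies $t-\bar t\in[\frac1{20},\frac38]$ and $|x-\bar x|\le\frac34$. We divide the segment from $\bar z$ to $z$ into at most $Cr_2^{-2}$ equal steps, each of duration between $2\bar r^2$ and $5\bar r^2$. Each step has spatial length at most $75\bar r^2\le\bar r$. Proposition \ref{prop:spread} carries the lower bound along the cylinders of radius $\bar r$ at these points, losing a factor $\lambda$ each time. This proves \eqref{eq:weak}.

Now let $z'$ maximize $(\frac12-|z-z_-|)^\beta|h(z)|$ over $\mathcal K$. We may assume that the maximum is positive. With $d=\frac12-|z'-z_-|$, we have $|h|\le2^\beta|h(z')|$ in $Q_{d/2}(z')$. By \eqref{eq:scaled} with exponent $\frac12$, there is a constant $\theta\in(0,r_2]$ such that $|h|\ge\frac12|h(z')|$ in $Q_{\theta d}(z')$. Hence \eqref{eq:weak} gives
\[
\inf_{Q^+}|h|\ge c\,d^\beta|h(z')|\ge c\,8^{-\beta}\|h\|_{Q_{3/8}(z_-)}.
\]
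Finally, \eqref{eq:scaled} with $r=\frac1{16}$, applied at every point of $Q^-$, yields $\|h\|_{C^\gamma(Q^-)}\le C\|h\|_{Q_{3/8}(z_-)}$.
\end{proof}

\section{Sharpness of the main result}\label{sec:sharp}

\begin{example}\label{ex:simple}
\begin{itemize}
\item[(i)] \emph{Finite order is needed.} Let $\Gamma$ be the heat kernel, extended by zero to nonpositive times. The functions $u=\Gamma(t+\frac12,x-3e_1)$ and $v=\Gamma(t+\frac12,x+3e_1)$ are bounded and caloric in $Q_2$, and they have the same zeros. For $t>-\frac12$ their quotient is $\exp(-3x_1/(t+\frac12))$, which is unbounded in $Q_1$.
\item[(ii)] \emph{The exponents are optimal.} For $n=1$, $A=A(x)$ and $u\equiv1$, the solution $v=\int_0^xA^{-1}$ belongs to $C^\gamma$ with $\gamma>1$ only if $A\in C^{\gamma-1}$. Next, let $n,N\ge2$ and $\gamma'\in(0,\gamma)\setminus\N$, and take $u=\operatorname{Re}(x_1+ix_2)^N$ and $v=|x|^{\gamma'}u$. Then $\Delta v=c|x|^{\gamma'-2}u\in C^{N+\gamma'-2}$, but $v/u\notin C^\gamma$.
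\item[(iii)] \emph{The form of the Harnack inequality.} Let $w=e^{ax_1+a^2t}$ with $a\to\infty$. The pair $(u,v)=(1,w)$ shows that a waiting time is needed. The pair $(u,v)=(w,1)$ shows that the constant cannot depend only on the zero set, which is empty here.
\end{itemize}
\end{example}

Our last example shows that uniform ellipticity alone is not enough. It is a self-similar variant of the mode switching constructions of Pli\'s \cite{Pli63} and Miller \cite{Mil74}. Self-similarity keeps the vanishing order finite.

\begin{example}\label{ex:rough}
\emph{There are a bounded, measurable, symmetric, uniformly elliptic matrix $A$ on $\R^3$ and a stationary solution $u$ satisfying \eqref{eq:N} with the following property. For every $M>0$ there is a stationary solution $v$ with $Z(v)=Z(u)$ such that $v/u=M$ in one half-space and $v/u=1$ in the other.}

We use coordinates $(x_1,x_2,y)$. Let $N\ge3$ be large and $\eps=2^{-N}$. Fix $\chi\in C_c^\infty((1,3))$ with $\chi=1$ on $[1.1,2.9]$, and set
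\[
\phi(y)=\chi(y)\big(\eps^2y^2+(y-1.2)_+^3\big),\qquad w=\sum_{l\in\mathbb Z}\eps^l\phi(2^ly)\cos(2^lx_{[l]}),
\]
where $x_{[l]}=x_1$ for even $l$ and $x_{[l]}=x_2$ for odd $l$. Then $w=0$ for $y\le0$. For $y>0$ we have $|D^iw|\le Cy^{N-i}$ when $i\le2$, so $w\in C^2(\R^3)$. Moreover,
\begin{equation}\label{eq:selfsim}
w(x_2/2,x_1/2,y/2)=\eps\,w(x_1,x_2,y).
\end{equation}

We look for a bounded, symmetric, uniformly elliptic $2\times2$ matrix $a$ with $\partial_y^2w+\dv_x(a\nabla_xw)=0$ for $y>0$. By \eqref{eq:selfsim}, it suffices to consider $y\in[1,2)$. There,
\[
w=f(y)\cos x_1+g(y)\cos2x_2,\qquad f=\phi,\quad g=\eps\phi(2\,\cdot).
\]
On $[1.1,1.45]$ the functions $f,f'',g,g''$ are positive, and we take $a=\operatorname{diag}(f''/f,\,g''/(4g))$. On $[1.5,2)$ we have $g=0$, and we take $a=\operatorname{diag}(f''/f,1)$. In the two remaining intervals, all constants below are independent of $\eps$.
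\begin{itemize}
\item On $(1.45,1.5)$ we have $f,f''\asymp1$ and $|g|+|g''|\le C\eps$. Put $a_0=\operatorname{diag}(f''/f,1)$ and
\[
X=(4g-g'')\sin x_1\,(\cos x_1\cos2x_2,\ \sin x_1\sin2x_2),
\]
so that $\dv_xX=(4g-g'')\cos2x_2$.
\item On $[1,1.1)$ we have $g,g''\asymp\eps$ and $|f|+|f''|\le C\eps^2$. Put $a_0=\operatorname{diag}(1,\,g''/(4g))$ and
\[
X=(f-f'')\sin2x_2\,(2\sin x_1\sin2x_2,\ \tfrac12\cos x_1\cos2x_2),
\]
so that $\dv_xX=(f-f'')\cos x_1$.
\end{itemize}
In both cases $\partial_y^2w+\dv_x(a_0\xi+X)=0$ and $|X|\le C\eps|\xi|$, where $\xi=\nabla_xw$. We set $a=a_0$ where $\xi=0$, and elsewhere
\[
a=a_0+\frac{X\otimes\xi+\xi\otimes X}{|\xi|^2}-\frac{(X\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}.
\]
Then $a\xi=a_0\xi+X$ and $|a-a_0|\le C\eps$. So $a$ is uniformly elliptic if $N$ is large.

Let $A=\operatorname{diag}(a(x,|y|),1)$. Both $w_\pm=w(x,\pm y)$ are weak solutions of $\dv(A\nabla w_\pm)=0$ in $\R^3$. We take $u=w_++w_-$ and $v=Mw_++w_-$.

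It remains to check \eqref{eq:N}, up to normalization. A ball of radius $r\le1$ contains a horizontal disc of diameter $r$ at a height $|y|\ge r/2$. Choose $l$ with $2^l|y|\in[1.3,2.6)$. Then $\phi(2^l|y|)\ge10^{-3}$ and $2^lr\le5.2$. At this height, only the $l$-th term of the series depends on $x_{[l]}$. Hence the oscillation of $u$ on the disc is at least $c\,2^{-lN}(2^lr)^2\ge c\,r^N$. Thus \eqref{eq:N} holds, while $v/u$ is discontinuous for $M\ne1$ and violates any Harnack inequality as $M\to\infty$.
\end{example}

\end{document}
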